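\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\Ns}{\mathscr N}
\renewcommand{\O}{\mathscr O}
\newcommand{\Hs}{\mathscr H}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\title{A Riemann existence theorem for $p$-adic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

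\begin{document}

\begin{abstract}
Let $U$ be a smooth algebraic variety over a complete algebraically closed $p$-adic field. In contrast with the complex case, an integrable connection on $U^{\an}$ need not be algebraic. Under a non-Liouville condition on the differences of the exponents, we prove that it is algebraic if, and only if, its pull-back to every algebraic curve has a controlling graph with finitely many edges. The dimension is arbitrary, and no regularity, solvability or Frobenius structure is assumed. The proof rests on a Turrittin decomposition for modules that are not known to be meromorphic, and on an extension theorem across normal crossings divisors.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Over the complex numbers, every integrable connection on the analytification of a smooth algebraic variety comes from an algebraic one. This is Deligne's form of the Riemann existence theorem \cite{Del}. Over a $p$-adic field, it is already false on the affine line. If $f$ is an entire function that is not a polynomial, the equation $y'=fy$ is not isomorphic to an algebraic one, because invertible entire functions are constant. The failure can be seen on the radius of convergence of the solutions, which decreases at infinity faster than any power of $|x|$.

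One half of the $p$-adic theory has long been available. The comparison theorems of Kiehl, Baldassarri, Chiarellotto and Andr\'e--Baldassarri \cite{Kie,Bal87,Chi,AB} imply that analytification is fully faithful under non-Liouville conditions. They all start from an algebraic connection. To our knowledge, existence results were confined to special classes: finite \'etale covers \cite{Lut}, modules with maximal radii on annuli and polyannuli \cite{CM2,Gac}, solvable modules on curves \cite{CM4}, and connections attached to de Rham local systems \cite{DLLZ}.

On a Berkovich curve, the radii of convergence of any connection factor through a locally finite graph \cite{Pul,PP2,Ked15}. Poineau and Pulita bound the size of this controlling graph when the radii are log-affine at infinity \cite{PP4}, and they show that log-affinity governs the finite dimensionality of de Rham cohomology \cite{PP5}. Algebraic connections have this property. In the present paper, we prove that it characterizes them, in every dimension.

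Let $K$ be a complete algebraically closed extension of $\Q_p$, and let $U$ be a smooth $K$-variety. A \emph{test curve} is a smooth affine curve $C$ over a complete algebraically closed extension $L$ of $K$, together with a morphism $C\to U_L$. At each point at infinity of $C$, a connection on $U^{\an}$ induces a differential module on a punctured disk. This module has \emph{finite slope} if its radius of convergence at the generic point of $|t|=\rho$ is at least a fixed power of $\rho$, for $\rho$ small.

We use a condition (DNL), which excludes Liouville numbers among the differences of the Christol--Mebkhout exponents (Definition~\ref{def:DNL}). It is empty in rank one. By \cite{Bal82}, it holds for a meromorphic module whose formal exponents are algebraic numbers.

\begin{thmi}\label{th:main}
Let $\F$ be a vector bundle with integrable connection on $U^{\an}$ that satisfies (DNL) at the points at infinity of all test curves. The following are equivalent:
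\begin{enumerate}
\item $\F$ is the analytification of an algebraic connection on $U$;
\item the pull-back of $\F$ to every test curve is algebraic;
\item the pull-back of $\F$ to every test curve has finite slope at infinity;
\item on every test curve, endowed with a finite pseudo-triangulation $S$, the controlling graph $\Gamma^{\mathrm{lin}}_{S,1}(\F)$ has finitely many edges.
\end{enumerate}
Every horizontal morphism between two such connections is algebraic. In particular, the algebraic structure is unique.
\end{thmi}

As in \cite{PP4}, $\Gamma^{\mathrm{lin}}_{S,1}(\F)$ is the controlling graph of the first radius, with the break points of that radius counted as vertices. On curves, algebraicity can also be read off from de Rham cohomology (Corollary~\ref{cor:coh}).

The starting point is a decomposition theorem that needs no Liouville condition. For a differential module $M$ on a punctured disk and $\psi\in K[t^{-1}]$, let $M(\psi)$ be obtained by adding $\psi$ to the action of $t\,d/dt$. We call $M$ a \emph{Robba module} if all its radii are maximal.

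\begin{thmi}\label{th:T}
Let $M$ be a differential module of finite slope on a punctured disk. After pulling back by $t\mapsto t^e$ for some $e\ge1$ and shrinking the disk, we have
\[
M=\bigoplus_i M_i(\psi_i),
\]
where the $M_i$ are Robba modules and the $\psi_i\in K[t^{-1}]$ are distinct modulo $\Z_p$.
\end{thmi}

The convergent Turrittin theorems of \cite{Bal82,PP5} assume that $M$ is meromorphic, which is what we have to prove. The one of \cite{Ked15} concerns modules that are solvable at a boundary of positive radius. Finite slope is the counterpart of Ramero's condition of bounded ramification for \'etale sheaves \cite{Ram}.

In higher dimension, the difficulty lies at the crossings and the turning points of the boundary. The theory of good formal structures does not apply, since there is no formal completion to start from. We construct the Deligne--Malgrange lattice \cite{Mal} directly on surfaces, by induction on the rank and blowing up. We then reach all dimensions by a rationality argument along lines.

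Several ideas come from earlier work. The termination of the blow-ups is modeled on the positivity of irregularity in Kedlaya's work on formal connections \cite{Ked10}. Proposition~\ref{prop:slope} is an analytic version of a known property of formal connections \cite{And}. Projectors like those of Lemma~\ref{lem:proj} appear in \cite{Ked07}, and the Berkovich spectrum of a connection is studied in \cite{Azz}.

\subsection*{Structure of the paper}
Section~1 treats the punctured disk and proves Theorem~\ref{th:T}. Section~2 studies families of punctured disks and defines the lattices. Section~3 proves that the lattices are coherent on surfaces. Section~4 proves Theorem~\ref{th:main}.

\subsection*{Notation}
Analytic spaces are those of Berkovich. An \emph{extension} of $K$ is complete and algebraically closed. We set $\omega:=|p|^{1/(p-1)}$. A \emph{connection} is a vector bundle with an integrable connection, and $r$ is its rank. A vector field and its action on a connection are denoted by the same letter.

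We write $\D$ for a closed disk with coordinate $t$, which we shrink when needed. We set $\D^*:=\D-\{0\}$, $\T_\rho:=\{|t|=\rho\}$ and $\theta:=t\,d/dt$. To \emph{ramify} means to pull back along $t=\tau^e$; we usually rename $\tau$ as $t$. We fix a $\Q$-linear map $\nu\colon K\to\Q$ with $\nu(1)=1$, and extend it when we extend $K$.

\section{Differential modules on a punctured disk}

\subsection{Spectral radii}
Let $V$ be a smooth affinoid space, possibly a point, and let $\F$ be a connection on $V\times(\D^*)^k$. For a differential operator $P$ on $\F$ and $\rho=(\rho_1,\dots,\rho_k)$, we denote by $|P|_{V,\rho}$ the spectral radius of $P$ on the sections over $V\times\T_\rho$. We omit $V$ if it is a $K$-point.

\begin{lemma}\label{lem:sp}
\begin{enumerate}
\item The function $\log|P|_{V,\rho}$ is convex in $\log\rho$. If it is bounded above, it is non-decreasing in each $\rho_i$. Over the product of $V$ with closed annuli, the spectral radius of $P$ is at most the maximum of $|P|_{V,\rho}$ at the vertices.
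\item Assume that $k=1$ and that $P$ is $\O(V)$-linear. The spectral radius $|P|_{y,\rho}$ on the fiber over $y\in V$ is upper semi-continuous in $y$. Its maximum is $|P|_{V,\rho}$, and it is attained on the Shilov boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the product of $V$ with closed annuli, write $\F$ as a direct summand of $\O^N$ and extend $P$ by zero. The norm of $P^n$ over $V\times\T_\rho$ is the supremum of the log-convex functions $|t^{-j}P^n(t^jf)|_\rho/|f|$, for $j\in\Z^k$ and $f\in\O(V)^N$. The norm of a section on the product is the maximum of its norms at the vertices. This gives i).

In ii), it is enough to let $f$ run through a basis. Moreover $t^{-j}P^n(t^jf)$ is a polynomial in $j$, so finitely many $j$ suffice. The norm of $P^n$ on the fiber is therefore continuous in $y$ and satisfies the maximum principle. Take the infimum of the $n$th roots.
\end{proof}

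Let $\theta$ now be a sum of some of the $t_i\partial_{t_i}$, and set $\|\theta\|_{V,\rho}:=\max(1,|\theta|_{V,\rho})$. Suppose that a vector field $\xi$ has norm at most $\lambda$ on functions and spectral radius less than $\lambda$ on $\F$. Then $s\mapsto\sup_n\lambda^{-n}|\xi^ns|$ is an equivalent module norm, for which $\xi$ has norm at most $\lambda$. Hence, for every Laurent monomial $g$ in the $t_i$,
\begin{equation}\label{eq:g}
|g|_\rho\,\|\theta\|_{V,\rho}=\max(|g|_\rho,|g\theta|_{V,\rho}).
\end{equation}
The same norms show that ramification of index $e$ does not change the quantity $\max(|e|^{-1},|\theta|_{V,\rho})$, where $\theta$ and $\rho$ refer to the original variable.

\begin{lemma}[Splitting]\label{lem:split}
Let $g\ne1$ be a monomial with non-negative exponents such that $|g|_\rho\|\theta\|_{V,\rho}$ is bounded, and set $\xi:=g\theta$. Let $0<\eps<\gamma$, and let $a_1,\dots,a_m\in\O(V)$ satisfy $|a_i-a_j|\ge\gamma$ everywhere, for $i\ne j$. Assume that, for one value of $\rho$,
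\[
\Big|\prod_i(\xi-a_i)\Big|_{V,\rho}<\eps\gamma^{m-1}.
\]
After shrinking the disks, $\F$ is a direct sum of connections $\F_i$ such that $|\xi-a_i|_{V,\rho}<\eps$ on $\F_i$ for all $\rho$. If the $a_i$ are constant, the projectors are limits of polynomials in $\xi$ over each $V\times\T_\rho$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sp}, we may shrink the disks so that the inequality holds for all $\rho$, and so that $|g|<\gamma$. Let $W$ be the product of $V$ with closed annuli. Let $\mathscr B$ be the commutative Banach algebra of operators on $\F(W)$ generated by $\xi$, the $a_i$ and the $(a_i-a_j)^{-1}$. At each point of its spectrum, one index satisfies $|\xi-a_i|<\eps$, and the others satisfy $|\xi-a_j|\ge\gamma$. Shilov's idempotent theorem \cite[7.4.1]{Ber} gives orthogonal idempotents $e_i\in\mathscr B$, with sum $1$, such that $(\xi-a_i)e_i$ has spectral radius less than $\eps$.

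Let $i\neq j$. On the bounded operators $T=e_iTe_j$ that commute with $a_1,\dots,a_m$, we have
\[
(\ad\xi)T=(a_i-a_j)T+(\xi-a_i)T-T(\xi-a_j).
\]
The three terms are commuting operators in $T$. So $\ad\xi$ is invertible on this space, and its inverse has spectral radius at most $1/\gamma$.

For $f\in\O(W)$, we have $(\ad\xi)^n(e_ife_j)=e_i\,\xi^n(f)\,e_j=O(|g|_W^n)$. Hence $e_ife_j=0$, and the $e_i$ are $\O$-linear. For a vector field $\eta$, the operator $e_i\eta e_j$ is then $\O$-linear. The bracket with $\xi$ has norm at most $|g|_W$ on vector fields, in a logarithmic frame. By integrability, the same argument gives $e_i\eta e_j=0$. So the $e_i$ are horizontal.

The image of $e_i$ is the set of $s$ with $\limsup|(\xi-a_i)^ns|^{1/n}<\gamma$. The decompositions for different $W$ therefore glue.
\end{proof}

\begin{lemma}\label{lem:pic}
Every line bundle on $\D^m\times(\D^*)^k$ is trivial.
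\end{lemma}
\begin{proof}
Let $W_n:=\{|t_i|\ge\rho_n\text{ for all }i\}$, with $\rho_n/\rho_{n-1}\to0$. Line bundles on products of closed disks and annuli are trivial \cite[3.25]{vdP}, so there is a basis $e_n$ on $W_n$. A unit on $W_n$ has the form $ct^j(1+h^++h^-)$, where $|h^\pm|<1$ and $h^-$ collects the monomials with a negative exponent. The function $ct^j(1+h^+)$ is a global unit, and $|h^-|\le\rho_n/\rho_{n-1}$ on $W_{n-1}$. After multiplication by global units, the $e_n$ therefore converge to a basis.
\end{proof}

\subsection{Modules of finite slope}
Let $M$ be a connection on $\D^*$. Let $R_1(\rho)\le\dots\le R_r(\rho)\le1$ be its normalized radii of convergence at the generic point of $\T_\rho$. Thus $M$ is a Robba module if $R_1=1$ identically. We use the following results.

\begin{itemize}
\item[(R1)] The function $-\log(R_1\cdots R_i)$ is convex and piecewise affine in $\log\rho$, with slopes in $\frac1{r!}\Z$ \cite[11.3.2]{Ked}.
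\item[(R2)] If it is affine and $R_i<R_{i+1}$ on an open annulus, then $M$ splits there as a direct sum separating the first $i$ radii \cite[12.4.2]{Ked}.
\item[(R3)] Let $\sum P_j\theta^{r-j}$ be the monic operator of a cyclic vector. Let $\lambda_j$ be the absolute values at $\rho$ of the roots of $\sum P_jT^{r-j}$, in decreasing order. Then $\max(1,\lambda_j)=\max(1,\omega/R_j)$, and this equals $\|\theta\|_\rho$ for $j=1$ \cite[6.5.4]{Ked}.
\item[(R4)] Direct image by $t\mapsto t^p$ replaces a radius $R>\omega$ by $R^p$ and $p-1$ copies of $\omega^p$. It replaces a radius $R\le\omega$ by $p$ copies of $|p|R$ \cite[10.5.1]{Ked}. In both cases the product is $|p|^pR^p$.
\item[(R5)] For $b\in K$, the radius of $\O(b)$ is a continuous decreasing function of the distance from $b$ to $\Z_p$. It equals $1$ exactly when $b\in\Z_p$ \cite[IV.7.3]{DGS}.
\end{itemize}

The \emph{slope} of $M$ is $q:=\lim_{\rho\to0}\log R_1(\rho)/\log\rho\in[0,\infty]$. If it is finite, (R1) shows that all the radii are log-affine near $0$ and that $q\in\frac1{r!}\Z$. It is then the least number such that $\|\theta\|_\rho=O(\rho^{-q})$. Ramification multiplies it by $e$.

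\begin{proof}[Proof of Theorem~\ref{th:T}]
Assume first that $K$ is spherically complete. We may assume that $M$ stays indecomposable after any ramification and shrinking. By (R2), the radii of each $M(\psi)$ are then equal near $0$. By Lemma~\ref{lem:pic}, $\theta$ acts on $\det M$ as $\theta+f$, and $f$ is meromorphic by (R3). After twisting, we may assume that $\det M$ has slope $0$. After ramifying, we may assume that the slope $q$ of $M$ is an integer.

\smallskip
$\bullet$ \emph{An optimal twist exists.} For $a\in K$, set
\[
M_a:=M(-at^{-q}),\qquad \mu(a):=\lim_{\rho\to0}\rho^q/R_1(M_a,\rho),\qquad \mu_0:=\inf_a\mu(a).
\]
We have $M_{a+b}=M_a\otimes\O(-bt^{-q})$ and $\O(-bt^{-q})\subseteq\mathrm{Hom}(M_a,M_{a+b})$. Hence, for $\mu_1>\mu_0$, the set $\{\mu\le\mu_1\}$ is a coset of the analogous set for the trivial module. It is a closed disk if $q>0$. By (R5), it is a finite union of closed disks if $q=0$. By spherical completeness, $\mu_0=\mu(a_0)$ for some $a_0$.

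\smallskip
$\bullet$ \emph{We have $\mu_0=0$ if $q>0$, and $\mu_0=1$ if $q=0$.} Assume the contrary. Near $0$, the radii of $M_{a_0}$ equal $\rho^q/\mu_0$. If $q>0$, set $N:=M_{a_0}$. If $q=0$, let $N$ be the direct image of $M_{a_0}$ by $t\mapsto t^{p^m}$, with $m$ large. In both cases, the radii of $N$ near $0$ are constant multiples of $\rho^q$ and are less than $\omega$.

On a small annulus, $N$ has a cyclic vector with monic operator $P=\sum_{j=0}^nP_j\theta^{n-j}$, where each non-zero $P_j$ has a dominant monomial. Fix an interior radius $\rho$. If $P_j$ lies on the Newton polygon at $\rho$, its dominant monomial has the form $p_jt^{-jq}$. Indeed, otherwise it would cross the polygon at a nearby radius. Let $a$ be a root of least absolute value of $\sum p_jT^{n-j}$, where the sum is over those $j$. Then $|at^{-q}|_\rho=\lambda_n>1$.

The module $N(-at^{-q})$ has operator $P(\theta+at^{-q})=\sum P'_j\theta^{n-j}$. We have $|P_j'|\le\lambda_1\cdots\lambda_j$ for all $j$. For $j=n$ the inequality is strict: the dominant terms cancel, and the terms involving derivatives of $at^{-q}$ are smaller by a factor at least $\lambda_n$. Hence $\max_j|P'_j|<|P_n|$. By (R3), the twist strictly increases the product of the radii of $N$ at $\rho$.

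If $q=0$, this twist is the direct image of $M_{a_0+p^ma}$, and (R4) applies. In both cases, we obtain $a_1\in K$ and a radius $\rho$ such that
\[
\rho^{rq}\Big/\prod_jR_j(M_{a_1},\rho)<\mu_0^r.
\]
As a function of $\rho$, the left-hand side is log-convex and bounded. It therefore decreases to $\mu(a_1)^r$ as $\rho\to0$. This contradicts the definition of $\mu_0$.

\smallskip
$\bullet$ \emph{Conclusion.} If $q>0$, then $M_{a_0}$ has slope less than $q$, and so does its determinant. This forces $a_0=0$, which is absurd. So $q=0$, and $M_{a_0}$ is a Robba module near $0$. It remains to group the summands according to the classes modulo $\Z_p$.

\smallskip
$\bullet$ \emph{General $K$.} Apply the above over a spherically complete extension $L$. By (R3) and (R5), the set of $\psi\in L[t^{-1}]$ such that $M_L(-\psi)$ has $R_r=1$ near $0$ is $\bigcup_i(\psi_i+\Z_p)$. It is stable under the isometric $K$-automorphisms of $L$. These act transitively on the $L$-points above any point of $\A_K^{1,\an}$ \cite[Corollary 2.20]{PP2}. So the orbit of an element of $L-K$ contains a disk, and we get $\psi_i\in K[t^{-1}]$. By (R2), the Robba part of $M(-\psi_i)$ splits off over $K$. These summands give the decomposition.
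\end{proof}

\subsection{Admissible modules}
A number $\alpha\notin\Z$ is \emph{Liouville} if $\liminf_{|n|\to\infty}|\alpha-n|^{1/|n|}<1$, where $n\in\Z$ and $|n|$ is its usual absolute value. Christol and Mebkhout attach an exponent to every Robba module. If the exponent has non-Liouville differences, their Fuchs theorem gives a basis in which $\theta$ has a constant matrix, whose eigenvalues represent the exponent \cite{CM2}, \cite[13.6.1]{Ked}.

\begin{definition}\label{def:DNL}
The module $M$ satisfies \emph{(DNL)} if, for every ramification $M'$ of $M$ and every $\psi\in K[t^{-1}]$, every Robba module that is a direct summand of $M'(\psi)$ near $0$ has an exponent with non-Liouville differences. It is \emph{admissible} if, moreover, it has finite slope.
\end{definition}

Admissibility is preserved by ramification, by direct summands and by meromorphic twists of rank one.

A \emph{model} is a module $\bigoplus_i(\O^{r_i},\theta+\psi_i+A_i)$. Here the $\psi_i\in t^{-1}K[t^{-1}]$ are distinct, and each $A_i$ is a constant matrix whose differences of eigenvalues are neither Liouville numbers nor non-zero integers. By Theorem~\ref{th:T} and the Fuchs theorem, every sufficiently divisible ramification of an admissible module is isomorphic to a model near $0$.

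Choose a basis $(e_j)$ of a model in which the $A_i$ have Jordan form, and let $a_j$ be the eigenvalue of $e_j$. Set
\[
\ord\Big(\sum s_je_j\Big):=\min_j\big(\ord_0(s_j)+\nu(a_j)\big).
\]
We call a section \emph{meromorphic} if its order is not $-\infty$. There is no non-zero morphism between blocks with different $\psi_i$, because $|\theta f|_\rho\le|f|_\rho$ for every function $f$. By Laurent expansion, a morphism of models then sends $e_j$ to a finite combination of vectors $t^ke'_l$ with $k+a_l'=a_j$. So the order is an invariant, and morphisms preserve meromorphic sections. On an admissible module, we define the order by ramifying and dividing by $e$. It does not depend on the coordinate.

Let $M$ be admissible of slope at most $q$, with $q\in\Q_{>0}$. In a model basis, the original operator $\theta$ has matrix $\mathrm{diag}(b_1,\dots,b_r)\,t^{-q}$, up to terms with smaller poles. The \emph{leading polynomial} of $M$ is
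\[
\chi:=\prod_j(T-b_j)=T^r+\sigma_1T^{r-1}+\dots+\sigma_r.
\]
It equals $T^r$ exactly when the slope is less than $q$. By invariance under $\tau\mapsto\zeta\tau$, for $\zeta^e=1$, we have $\sigma_l=0$ unless $lq\in\Z$. Computing in the model gives
\begin{equation}\label{eq:lead}
\lim_{\rho\to0}\rho^q\|\theta\|_\rho=\max_j|b_j|,\qquad
\limsup_{\rho\to0}|Q(t^q\theta)|_\rho\le\max_j|Q(b_j)|,
\end{equation}
where the second formula is for $q\in\Z$ and $Q\in K[T]$. Applying \eqref{eq:g} and the first formula to $M(-at^{-q})$, we get
\begin{equation}\label{eq:near}
|t^q\theta-a|_\rho<\eps\text{ for all small }\rho\quad\Longrightarrow\quad|b_j-a|\le\eps\text{ for all }j.
\end{equation}

\begin{lemma}\label{lem:proj}
Let $(\O^r,\theta+A)$ be a model and let $a$ be an eigenvalue of $A$. There exist $\kappa>1$ and polynomials $\Pi_n\in K[T]$, of degree at most $\kappa n$ and with coefficients bounded by $\kappa^n$, with the following property. Let $s=\sum s_jt^j$ be a section over $V\times\{\rho/\lambda\le|t|\le\rho\lambda\}$. Let $s^{(a)}$ be the component of $s_0$ in the generalized eigenspace of $a$. Then
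\[
|\Pi_n(\theta)s-s^{(a)}|\le(\kappa/\lambda)^n|s|\quad\text{on }V\times\T_\rho.
\]
\end{lemma}
\begin{proof}
Let $\beta$ run through the numbers $a'+j\ne a$, where $a'$ is an eigenvalue and $-n\le j\le n$. Set
\[
Q_n:=\prod_\beta\Big(\frac{T-\beta}{a-\beta}\Big)^r,\qquad\Pi_n:=1-(1-Q_n)^r.
\]
Then $\Pi_n(A)$ is the projector attached to $a$, and $\Pi_n(A+j)=0$ for the other $j\in[-n,n]$. If $j_0\in[-n,n]$ is $p$-adically closest to $a-a'$, then $|a-a'-j|\ge|j-j_0|$. The product of these factors over $j\ne j_0$ is at least $|(2n)!|\ge\omega^{2n}$. The remaining factor is controlled by the non-Liouville condition. So the coefficients of $\Pi_n$ grow at most exponentially in $n$. The same holds for the matrices $\Pi_n(A+j)$, uniformly in $j\in\Z$. Finally, $|s_jt^j|_\rho\le\lambda^{-n}|s|$ for $j\notin[-n,n]$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $M$ be admissible. A basis of $M$ in which $\theta$ has a meromorphic matrix is a basis of the meromorphic sections of $M$, over the field of meromorphic germs.
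\end{proposition}
\begin{proof}
Let $N$ be the span of the basis over that field. We argue by induction on $r$. After ramifying and twisting, $M$ is a model with $\psi_1=0$. Let $q$ be its slope and let $v$ be a cyclic vector of $N$. By (R3), the functions $t^{jq}P_j$ are holomorphic at $0$. So the vectors $t^{jq}\theta^jv$, for $0\le j<r$, span a lattice $\Lambda$ over $\{|t|\le\rho\}$ that is stable under $t^q\theta$. It is closed in $M(\T_\rho)$.

If $q>0$, the leading polynomial has at least two distinct roots. Lemma~\ref{lem:split} and \eqref{eq:lead} give a decomposition of $M$, which is non-trivial by \eqref{eq:near}. Its projectors are limits of polynomials in $t^q\theta$, so they preserve $\Lambda$. Hence $N$ splits accordingly, and we conclude by induction.

If $q=0$, let $s=\sum s_jt^j$ run through the basis of $\Lambda$, and take $\rho$ small. Lemma~\ref{lem:proj}, applied to $t^{-j}s$, shows that $s_j\in t^{-j}\Lambda$. The constant vectors $s_j$ span $K^r$. So $N$ contains the model basis, and the result follows by dimension.
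\end{proof}

\section{Connections near a divisor}

Let $X$ be a smooth $K$-variety and let $D$ be a strict normal crossings divisor. Let $Y\to X^{\an}$ be an \'etale morphism, for instance an open immersion. We still write $D$ for the preimage of $D$ in $Y$.

An \emph{arc} is a germ of morphism from a smooth algebraic curve to $X$, over an extension of $K$, that meets $D$ exactly at its center, together with a lift to $Y$. In Sections 2 and 3, $\F$ is a connection on $Y-D$ that is \emph{admissible}, meaning that its pull-back to every arc is admissible. This is preserved by direct summands and by twists by closed meromorphic forms. It is also preserved by \'etale covers, ramification along $D$, blow-ups of points of $D$, and enlarging $D$.

Coordinates are always algebraic. Near a point of the smooth locus of $D$, take \'etale coordinates $(y,t)$ with $D=\{t=0\}$. They give tubular neighborhoods $V\times\D$, with $V$ a connected affinoid domain of $D$ \cite[1.18]{Kie}. We call these \emph{charts}. Their fibers $\{y\}\times\D$ are arcs.

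\subsection{The leading polynomial}
Fix a chart. By Lemma~\ref{lem:sp}, the slopes of the fibers attain their maximum $q$ at a Shilov point, and $\|\theta\|_{V,\rho}=O(\rho^{-q})$. We call $q$ the slope of the chart.

\begin{proposition}\label{prop:chi}
Assume that $q>0$. There exists $\chi\in\O(V)[T]$ whose value at every $y\in V$ is the leading polynomial $\chi_y$ of the fiber, relative to $q$.

For each $y$, after ramifying and passing to a finite \'etale Galois cover of a neighborhood of $y$, the connection $\F$ has a direct sum decomposition that separates the distinct roots of $\chi_y$.
\end{proposition}
\begin{proof}
After ramifying, which only rescales the roots, we have $q\in\Z$. The polynomial $\chi_y$ is Galois invariant, so it lies in $\Hs(y)[T]$ by the Ax--Sen--Tate theorem. Choose a finite \'etale Galois cover of a neighborhood of $y$, with group $G$, having a single point $y'$ above $y$ and such that $\chi_y$ splits over $\Hs(y')$.

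Let $b_1,\dots,b_m$ be the distinct roots. Fix $\gamma>0$ less than their mutual distances, and let $\eps<\gamma$. Choose functions $a_i$ near $y'$ with $a_i(y')$ very close to $b_i$. By \eqref{eq:lead}, the inequality of Lemma~\ref{lem:split} holds for some $\rho$ on the fiber over $y'$. By Lemma~\ref{lem:sp}, it holds over a connected $G$-stable neighborhood of $y'$. We get a decomposition $\bigoplus\F_i$, with ranks $r_i$.

By \eqref{eq:near}, at each point $z$ of that neighborhood, the $r_i$ roots of $\chi_z$ that come from $\F_i$ are within $\eps$ of $a_i(z)$. This proves the second assertion. It also shows that $\prod(T-a_i)^{r_i}$ approximates all the $\chi_z$ up to $O(\eps)$. So does its average under $G$, and $G$ does not depend on $\eps$.

Let $\sigma$ be a coefficient of the family $(\chi_y)$. By compactness, for each $\eps$, there is a finite affinoid cover of $V$ carrying functions $f_\alpha$ with $|f_\alpha-\sigma|\le\eps$. Bartenwerfer's theorem says that $H^1(V,\O^\circ)$ is killed by a non-zero constant (\cite{Bar}, see also \cite[Section 1]{KST}). Apply it to the cocycle $f_\alpha-f_\beta$. We get $f\in\O(V)$ with $|f-\sigma|=O(\eps)$, where the constant depends only on $V$. Letting $\eps\to0$ shows that $\sigma\in\O(V)$.
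\end{proof}

Since $\chi\neq T^r$, the slope does not change when $V$ is shrunk.

\subsection{The slope of a component}

\begin{lemma}\label{lem:det}
On a polydisk around a rigid point of $D$, we have $\det\F\simeq(\O,d+\alpha)$, with $\alpha$ closed and meromorphic along $D$. In a chart of slope $q$, the form $t^{\lfloor q\rfloor}\alpha$ is logarithmic.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pic}, $\det\F$ is free. In a chart, write $\alpha=f\,dt/t+\sum g_i\,dy_i$. By (R3), $f$ has a pole of order at most $q$. So do the $g_i$, since $\theta g_i=\partial_{y_i}f$. At a crossing, apply this along each component.
\end{proof}

\begin{proposition}\label{prop:slope}
The slope does not depend on the coordinates. It thus defines a number $q(F)\in\frac1{r!}\Z_{\ge0}$ for each irreducible component $F$ of $D$ in $Y$.

In a chart of slope $q$ where $V$ is a product of disks and circles, we have $|\partial_{y_i}|_{V,\rho}=O(\rho^{-q})$ for all $i$.
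\end{proposition}
\begin{proof}
Suppose that two overlapping charts have slopes $q<q'$. Choose a common rigid point where the leading polynomial of the second chart is not $T^r$. Ramify, which can be done compatibly for both charts near that point. Let $\G$ be the summand attached to a non-zero root. Then $\det\G$ has slope $eq'$ on the fiber of the second chart. By Lemma~\ref{lem:det} in the first chart, it has slope at most $eq$ on every transversal arc. This is a contradiction.

For the second part, ramify by $t=\tau^e$ and replace $y_i$ by $y_i-\tau$. This gives another chart, with the same sets $V\times\T_\rho$. In it, $\partial_\tau$ is replaced by $\partial_\tau+\partial_{y_i}$. By the first part and \eqref{eq:g}, these two commuting operators have spectral radius $O(|\tau|^{-eq-1})$. Hence $|\partial_{y_i}|_{V,\rho}=O(\rho^{-q-1/e})$ for every $e$. Convexity gives the result.
\end{proof}

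\subsection{Standard points and lattices}

\begin{definition}
A rigid point $z$ of the smooth locus of $D$ is \emph{standard} if, on a polydisk around $z$ and after ramifying, $\F$ has a basis $(e_j)$ in which the connection is
\[
d+d\Phi+A\,dt/t.
\]
Here $\Phi$ is diagonal and meromorphic along $D$, and $A$ is a constant Jordan matrix commuting with $\Phi$.
\end{definition}

This does not depend on the equation $t$. Indeed, if $u$ is a unit, then $(u/u(z))^A$ converges near $z$. The standard points form an open subset of $D(K)$.

\begin{proposition}\label{prop:standard}
The standard points are dense in $D$. On a chart of slope $0$, every rigid point has a polydisk neighborhood $V_1\subseteq V$ such that $\F$ is, over $V_1\times\D^*$, the pull-back of one fiber.
\end{proposition}
\begin{proof}
If the slope is $0$, the spectral radii of the $\partial_{y_i}$ are bounded uniformly in $\rho$. The Taylor operator $\sum_k(-y)^k\partial_y^k/k!$ then converges over $V_1\times\D^*$, for $V_1$ small. It identifies $\F$ with the pull-back of the fiber $y=0$. In particular, the point is standard.

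In general, argue by induction on $r$, on an arbitrary polydisk. Near a rigid point, a closed meromorphic form is of the form $d\phi+a\,dt/t$. By Lemma~\ref{lem:det}, we may therefore twist and assume that $\det\F$ is trivial. If the slope is still positive, then $\chi\ne T^r$ and $\sigma_1=0$. So $\chi$ has two distinct roots at some rigid point. Apply Proposition~\ref{prop:chi} and the induction hypothesis.
\end{proof}

Let $z$ be a standard point, with ramification index $e$ and eigenvalues $a_j$. For a section $s=\sum s_je_j$ defined near $z$ outside $D$, set
\[
\ord_z(s):=\tfrac1e\min_j\big(\ord_t(s_j)+\nu(a_j)\big).
\]
This is the infimum of the orders of $s$ along the transversal arcs near $z$, so it is independent of the choices. It is locally constant in $z$.

\begin{definition}
Let $c$ be a $\Q$-divisor supported on $D$. We denote by $\F^c$ the sheaf on $Y$ of the sections of $\F$, defined outside $D$, whose order at every standard point is at least the multiplicity of $c$. A point of $D$ is \emph{good} if every $\F^c$ is coherent near it.
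\end{definition}

It is enough to test the order on a dense set of standard points. Near a standard point, $\F^c$ is locally free. Indeed, it is the invariant part of the direct image of a sheaf $\bigoplus_j\O\,t^{k_j}e_j$.

\begin{lemma}\label{lem:good}
A point $z\in D$ is good in each of the following cases:
\begin{enumerate}
\item near $z$, $\F$ is a direct sum of connections for which $z$ is good;
\item $z$ is good for a twist of $\F$ by a closed meromorphic form;
\item the preimages of $z$ are good on a finite Galois cover of a neighborhood that is \'etale or obtained by ramifying along $D$;
\item $z$ is good for a larger normal crossings divisor;
\item $Y$ is a surface, $z$ is rigid, and all the points of the exceptional curve of the blow-up of $z$ are good.
\end{enumerate}
\end{lemma}
\begin{proof}
Case i) is clear. In ii), the twist shifts $c$ by $\nu$ of the residues. In iii), if $\pi$ is the cover, $\F^c$ is the invariant part of $\pi_*\big((\pi^*\F)^{\pi^*c}\big)$. In iv), give multiplicity $0$ to the new components.

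In v), the direct image of a lattice on the blow-up is a torsion-free coherent sheaf $\G$, equal to $\F^c$ outside $z$. On a punctured neighborhood of $z$, it agrees with the vector bundle $\G^{\vee\vee}$. Sections of $\F^c$ extend across $z$ by definition, and those of $\G^{\vee\vee}$ extend by Hartogs' theorem. So the two sheaves agree near $z$.
\end{proof}

\section{Extension across a divisor on a surface}

In this section $Y$ is a surface. We prove that every point of $D$ is good, by induction on $r$. We therefore assume this for all admissible connections of smaller rank, on all $Y$.

Let $(x,y)$ be coordinates at a rigid point, with $D\subseteq\{xy=0\}$. Let $q_1$ and $q_2$ be the slopes of $\{x=0\}$ and $\{y=0\}$; an axis outside $D$ has slope $0$. Set $\theta_x:=x\partial_x$ and $\theta_y:=y\partial_y$. Proposition~\ref{prop:slope} bounds their spectral radii when one of the two radii is fixed. By convexity, we get on the whole of $(\D^*)^2$
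\begin{equation}\label{eq:corner}
\max(\|\theta_x\|_\rho,\|\theta_y\|_\rho)=O(\rho_1^{-q_1}\rho_2^{-q_2}).
\end{equation}
If $q_1>0$, the coefficients $\sigma_l(y)$ of the leading polynomial along $\{x=0\}$ are analytic on $\D^*$. By \eqref{eq:lead} and \eqref{eq:corner}, they are meromorphic at $0$, and
\begin{equation}\label{eq:pole}
\ord_0\sigma_l\ge-l\,q_2.
\end{equation}

\subsection{Slope zero}

\begin{lemma}\label{lem:two}
Let $V$ be a smooth affinoid curve. Let $V'$ be a connected affinoid domain in its interior, and let $V_1\subseteq V'$ be a closed disk. There exists $h\in(0,1]$ such that $|f|_{V'}\le|f|_{V_1}^h|f|_V^{1-h}$ for all $f\in\O(V)$.
\end{lemma}
\begin{proof}
Take a skeleton $\Gamma$ of $V$ containing the three Shilov boundaries. On $\Gamma$, the function $\log|f|$ is subharmonic outside $\partial V$. Compare it with the function on $\Gamma$ that equals $1$ on $\partial V_1$, equals $0$ on $\partial V$, and is harmonic elsewhere. The latter is positive on $\Gamma\cap V'$. Take for $h$ its minimum there.
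\end{proof}

\begin{proposition}\label{prop:zero}
If all the components of $D$ through $z$ have slope $0$, then $z$ is good.
\end{proposition}
\begin{proof}
$\bullet$ \emph{Smooth points of $D$.} Take a chart $V\times\D$ and a connected affinoid neighborhood $V'$ of $z$ in the interior of $V$. We use Proposition~\ref{prop:standard} and ramify. Over some disk $V_1\subseteq V'$, the connection $\F$ is then the pull-back of a model $(\O^r,\theta+A)$.

Let $s$ be a section over $V\times\D^*$ and let $a$ be an eigenvalue of $A$. With the polynomials of Lemma~\ref{lem:proj}, set
\[
\ell(W,\rho):=\limsup_n\big|(\Pi_{n+1}-\Pi_n)(\theta)s\big|^{1/n}_{W\times\T_\rho}.
\]
Since $\|\theta\|_{V,\rho}$ is bounded, $\ell(V,\rho)$ is bounded. By Lemma~\ref{lem:proj}, $\ell(V_1,\rho)=O(\rho)$. Both bounds are independent of $s$. Over $V\times\T_\rho$, write $\F$ as a summand of a free module, and apply Lemma~\ref{lem:two} to the Laurent coefficients. We get $\ell(V',\rho)<1$ for all small $\rho$, independently of $s$.

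After shrinking $\D$, the sequence $\Pi_n(\theta)s$ thus converges on $V'\times\D^*$. Its limit $s^{(a)}$ is killed by $(\theta-a)^r$, because this holds over $V_1$.

Let $\Ns_a$ be the sheaf on $V'$ of the sections of $\F$ killed by $(\theta-a)^r$. Its global sections, for all $a$, generate a sub-connection of $\F$. The sections $s$ generate $\F$, because $V\times\D^*$ is quasi-Stein. Over $V_1$, we have $s=\sum_{j,a}t^j(t^{-j}s)^{(a)}$. So the sub-connection is all of $\F$.

On a fiber, the map $\bigoplus_a\ker(\theta-a)^r\otimes\O\to\F$ is injective. Indeed, the numbers $a$ are distinct modulo $\Z$, so every non-zero sub-connection of the source contains a non-zero constant vector. The map is therefore bijective. Fix $t_0\in\D^*(K)$. It follows that sections of the $\Ns_a$ that form a basis at $(y,t_0)$ form a basis on the whole fiber over $y$. Hence the $\Ns_a$ are vector bundles with connection on $V'$, and
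\begin{equation}\label{eq:N}
\F=\bigoplus_a\Ns_a\otimes_{\O_{V'}}\O.
\end{equation}
The sheaf $\F^c$ is the direct sum of the pull-backs of the $\Ns_a$ to $V'\times\D$, multiplied by $t^{\lceil c-\nu(a)\rceil}$. It is coherent.

\smallskip
$\bullet$ \emph{Crossings.} Use coordinates $(t,y)$. Take for $V$ an annulus in $y$, for $V'$ a circle inside it, and for $s$ a section over $(\D^*)^2$. Consider $\log\ell$ as a function of the logarithms of the two radii. It is convex, and it is bounded above by \eqref{eq:corner}. It is negative at one point by the first case. So it is negative on a smaller punctured bidisk, independently of $s$.

The argument above now gives \eqref{eq:N} with $V'$ replaced by $\D^*$. Each $\Ns_a$ is a summand of the restriction of $\F$ to $t=t_0$. So it is admissible of slope $0$, and it becomes a model after ramifying $y$. Its horizontal endomorphism $\theta_t$ is then a constant matrix. So $\F$ has a basis $(e_j)$ in which $\theta_t$ and $\theta_y$ act by commuting constant matrices. Choose it adapted to their common generalized eigenspaces. Then $\F^c$ is free, with a basis of the form $(t^{k_j}y^{l_j}e_j)$.
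\end{proof}

\subsection{Non-rigid points}

\begin{proposition}\label{prop:nonrigid}
Every non-rigid point $z$ of $D$ is good.
\end{proposition}
\begin{proof}
Take a chart around $z$, of slope $q$. If $q=0$, use Proposition~\ref{prop:zero}. If $\chi_z$ has two distinct roots, use Proposition~\ref{prop:chi}, the induction hypothesis and Lemma~\ref{lem:good}.

Otherwise $\chi=(T-a)^r$ with $a\in\O(V)$, because $\O(V)\to\Hs(z)$ is injective. Since $\sigma_1=-ra\ne0$, the slope $q$ is an integer. Twisting by $d(at^{-q}/q)$ lowers it. Slopes lie in $\frac1{r!}\Z_{\ge0}$, so we reach one of the first two cases after finitely many steps.
\end{proof}

\subsection{Rigid points}
Let $z\in D$ be rigid, with $x,y,q_1,q_2$ as above. Let $E$ be the exceptional curve of the blow-up of $z$, and set
\[
\delta(z):=q_1+q_2-q(E)\in\tfrac1{r!}\Z.
\]
Along $E$, use the coordinates $x$ and $u:=y/x$. The fibers are then the lines through $z$. Assume that $q(E)>0$. The coefficients $\sigma_l(u)$ of the leading polynomial are analytic for $u\ne0,\infty$. In the coordinates $y$ and $1/u$, they become $u^{lq(E)}\sigma_l$. Applying \eqref{eq:pole} at $u=0$ and at $u=\infty$, we find that
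\begin{equation}\label{eq:range}
\sigma_l\text{ is a Laurent polynomial with exponents in }[-lq_2,\ l\delta(z)-lq_2].
\end{equation}
Along a component of slope $0$, we agree to take $l=1$ and $\sigma_1=1$. Then \eqref{eq:pole} and \eqref{eq:range} remain true. In all cases some $\sigma_l$ is non-zero, so $\delta(z)\ge0$.

\begin{lemma}\label{lem:delta}
If $\det\F$ is trivial and $\delta(z)=0$, then $z$ is good.
\end{lemma}
\begin{proof}
If $q(E)=0$, then $q_1=q_2=0$ and Proposition~\ref{prop:zero} applies. Assume that $q(E)>0$. By \eqref{eq:range}, each $\sigma_l$ is a constant multiple of $u^{-lq_2}$. So the leading terms of $\theta_x+\theta_y$ on the lines through $z$ are $b_jx^{-q_1}y^{-q_2}$, with constants $b_j\in K$. These constants have sum zero and are not all zero. They thus take at least two values $a_1,\dots,a_m$.

Add both axes to $D$ and ramify them with the same index, so that $g:=x^{q_1}y^{q_2}$ is a monomial. Set $\xi:=g(\theta_x+\theta_y)$. By \eqref{eq:corner}, the boundedness assumption of Lemma~\ref{lem:split} holds. By Lemma~\ref{lem:sp}, the spectral radius of $\prod(\xi-a_i)$ on $\{|x|=|y|=\rho\}$ is computed on the generic line with $|u|=1$. It tends to $0$ with $\rho$, by \eqref{eq:lead}. So $\F$ splits on a punctured bidisk, and the splitting is non-trivial by \eqref{eq:near}. We conclude by induction and Lemma~\ref{lem:good}.
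\end{proof}

\begin{lemma}\label{lem:prox}
Let $F=\{x=0\}$ be a component of $D$, and let $\sigma_l\ne0$ be one of its coefficients. Let $z_1=z$, and let $z_{j+1}$ be the point above $z_j$ on the strict transform of $F$ in the blow-up of $z_j$. For every $m$, we have
\[
\delta(z_1)+\dots+\delta(z_m)\le q_2+\tfrac1l\ord_0\sigma_l.
\]
\end{lemma}
\begin{proof}
The functions $x/y^m$ and $y$ are coordinates at $z_{m+1}$. There, the curve $\{y=0\}$ has slope $q_2+mq_1-\sum_{j\le m}\delta(z_j)$. The coefficient $\sigma_l$ becomes $y^{-lmq_1}\sigma_l$. Apply \eqref{eq:pole}.
\end{proof}

\begin{theorem}\label{th:surface}
On a surface, the sheaves $\F^c$ are coherent.
\end{theorem}
\begin{proof}
Suppose that a point $z_0$ is not good. It is rigid by Proposition~\ref{prop:nonrigid}. After twisting near $z_0$, we may assume that $\det\F$ is trivial. By Lemma~\ref{lem:good} v), there is an infinite sequence of rigid points $z_j$ that are not good, with $z_{j+1}$ on the exceptional curve $E_j$ of $z_j$. By Lemma~\ref{lem:delta}, we have $\delta_j:=\delta(z_j)\ge1/r!$.

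By Lemma~\ref{lem:prox}, the strict transforms of a given component contain only finitely many $z_j$. Apply that lemma to $E_i$ at $z_{i+1}$. By symmetry, we may assume that $u(z_{i+1})\neq\infty$. By \eqref{eq:range}, the bound of the lemma is at most $\delta_i$, whether or not $u(z_{i+1})=0$. Hence
\[
\sum_{j>i,\ z_j\in E_i}\delta_j\le\delta_i,
\]
where $E_i$ also denotes its strict transforms.

In particular, $(\delta_j)$ is non-increasing, so it is eventually equal to some $\delta>0$. For large $i$, the inequality then shows that $z_{i+1}$ is the only point of the sequence on $E_i$. The other components are finite in number. So, for large $j$, the only component through $z_{j+1}$ is $E_j$, and $q(E_{j+1})=q(E_j)-\delta$. This is impossible, since slopes are non-negative.
\end{proof}

\section{Algebraization}

A connection on $U^{\an}$ is \emph{admissible} if it is admissible at the points at infinity of all test curves. This is preserved by algebraic pull-backs and by extensions of $K$. We may assume that $U$ is connected.

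\subsection{Uniqueness and localization}

\begin{lemma}\label{lem:ff}
Let $G_1$ and $G_2$ be algebraic connections with admissible analytifications. Every horizontal morphism $G_1^{\an}\to G_2^{\an}$ is algebraic.
\end{lemma}
\begin{proof}
On a curve, the morphism is meromorphic at infinity by Proposition~\ref{prop:unique}, hence algebraic.

In general, we may assume that the $G_i$ are free and that $U$ is finite over $\A^n$, \'etale above $0$. Let $f$ be an entry of the morphism and let $b\in\O(U)$. The trace of $bf$ is an entire function on $\A^n$. By the case of curves, it is a polynomial on a line through $0$ whose direction has algebraically independent coordinates over $K$. So it is a polynomial. Since this holds for all $b$, the function $f$ is rational. Being analytic, it is regular.
\end{proof}

\begin{lemma}\label{lem:open}
If a connection $\F$ on $U^{\an}$ is algebraic over a dense Zariski open subset $U'$, then it is algebraic.
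\end{lemma}
\begin{proof}
Write $\F=G^{\an}$ over $U'$. Let $F\subseteq U-U'$ be a prime divisor, with \'etale coordinates $(y,t)$ at its generic point. Choose an $L$-point of $F$ above the generic point, and consider the curve through it on which $y$ is constant. On this curve, $\F$ is trivial near $t=0$. By Proposition~\ref{prop:unique}, $G$ has a basis killed by $\partial_t$ over $L((t))$, hence also over $K(F)((t))$. This basis spans a $K(F)[[t]]$-lattice that is stable under the connection.

So $G$ extends in codimension one. Its reflexive extension to $U$ is coherent and carries a connection, hence is locally free. Near every rigid point, the isomorphism $G^{\an}\simeq\F$ is constant in horizontal bases. It therefore extends across the smooth points of the divisors, by Laurent expansion. It extends across the remaining locus by Hartogs' theorem.
\end{proof}

\subsection{Curves and surfaces}

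\begin{proposition}\label{prop:dim2}
Let $X$ be smooth and projective of dimension at most $2$, and let $D$ be a strict normal crossings divisor. Let $\F$ be an admissible connection on $(X-D)^{\an}$. Then $\F$ and the sheaves $\F^c$ are algebraic.
\end{proposition}
\begin{proof}
The sheaf $\F^c$ is coherent. On a surface this is Theorem~\ref{th:surface}, and on a curve every point of $D$ is standard. Let $N\ge1+\max_Fq(F)$ be an integer. At the standard points, we see that the connection sends $\F^c$ into $\F^c(ND)\otimes\Omega^1$. It thus corresponds to a linear map on the sheaf of first-order jets of $\F^c$. The result follows from GAGA \cite{Kop}.
\end{proof}

\subsection{Arbitrary dimension}
We will use twice the fact that, for fields $k\subseteq k'$, we have $k((T))\cap k'(T)=k(T)$.

\begin{theorem}\label{th:alg}
Every admissible connection $\F$ on $U^{\an}$ is algebraic.
\end{theorem}
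\begin{proof}
By Lemma~\ref{lem:open}, we may shrink $U$ at will. We argue by induction on $n=\dim U$. By Proposition~\ref{prop:dim2}, we may assume that $n\ge3$.

\smallskip
$\bullet$ \emph{A fibration.} By generic projection and shrinking, we have $U=X-D$. Here $X\to B$ is a smooth projective family of geometrically connected curves, $B\subseteq\A^{n-1}$ is affine and open, and $D$ is finite \'etale over $B$. We may also assume that there is a finite flat $B$-morphism $w\colon U\to\A^1_B$ that is \'etale above $w=0$. Set $Z:=\{w=0\}$. Near $Z$, we use $w$ and the coordinates of $B$ as coordinates.

By induction, $\F_{|Z}$ is algebraic. After shrinking $B$, fix an $\O(B)$-basis of its algebraic sections. The \emph{coefficients} of a section $s$ of $\F$ are the coordinates in this basis of the $(\partial_w^js)_{|Z}$, for $j\ge0$. They are functions on the base, and they determine the formal expansion of $s$ along $Z$.

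\smallskip
$\bullet$ \emph{Sections over a polydisk.} By Proposition~\ref{prop:standard}, there is a closed polydisk $\Delta\subseteq B^{\an}$ above which each sheet of $D$ lies in a polydisk where $\F$ has standard form. We translate its center to $0$. Then $\F^{-ND}=\F^0(ND)$ is a vector bundle on $X_\Delta$, and it is algebraic over $\O(\Delta)$ by GAGA. Take $N$ so large that, on the fibers, it is globally generated and has no $H^1$. Its module $W$ of global sections is then finite projective over $\O(\Delta)$ and commutes with base change.

A non-zero section on the fiber over $0$ has a non-zero coefficient. So, after shrinking $\Delta$, some $k$ coefficients define an isomorphism $W\simeq\O(\Delta)^k$. Let $s_1,\dots,s_k$ be the corresponding basis of $W$.

\smallskip
$\bullet$ \emph{Restriction to lines.} Let $L$ be an extension of $K$ and let $a\in L^{n-1}-\{0\}$. Let $B_a$ be the curve $\{\lambda\in\A^1_L:\lambda a\in B_L\}$. We use the index $a$ for pull-backs to $B_a$.

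Apply Proposition~\ref{prop:dim2} to a compactification of the surface $X_a$. It shows that $\F_a$ and $\F_a^{-ND}$ are algebraic. The direct image of the latter is an algebraic coherent sheaf $W_a$ on $B_a$. Standard forms restrict to standard forms, so $W_a$ is the pull-back of $W$ near $\lambda=0$.

By Lemma~\ref{lem:ff}, the two algebraic structures of $\F$ on the curve $Z_a$ agree. So the coefficients are algebraic linear forms on $W_a$. Consequently, \emph{the $s_i$ pull back to rational sections of $W_a$}.

Let $f$ be a coefficient of some $s_i$. Taking the coordinates of $a$ algebraically independent over $K$, we get
\[
f(\lambda a)\in K(a)[[\lambda]]\cap L(\lambda)\subseteq K(a,\lambda).
\]
Write $Q(a,\lambda)f(\lambda a)=P(a,\lambda)$, with polynomials $P$ and $Q\ne0$. Give weight $1$ to $a$ and weight $-1$ to $\lambda$. Since $f(\lambda a)$ has weight $0$, we may take $P$ and $Q$ homogeneous. Setting $\lambda=1$ shows that $f\in K(B)$.

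\smallskip
$\bullet$ \emph{The algebraic connection.} Choose $K$-linear combinations $e_1,\dots,e_r$ of the $s_i$ that form a basis of $\F$ at the points of $Z$ above $0$. Let $\Theta$ be the connection matrix in this basis. Its entries, in $dw$ and the differentials of the base, are rational functions on the scheme $X\times_B\mathrm{Spec}\,\O(\Delta)$.

The coefficients of the $e_i$ are rational, and the connection on $\F_{|Z}$ is algebraic. So the expansions of the entries of $\Theta$ along $Z$ are defined over $K(B)$. In a basis of $K(U)$ over $K(B)(w)$, their coordinates thus lie in
\[
\mathrm{Frac}(\O(\Delta))(w)\cap K(B)((w))=K(B)(w).
\]
Hence $\Theta$ is a rational integrable connection matrix on $U$.

\smallskip
$\bullet$ \emph{Continuation of the basis.} Shrink $B$ and $\Delta$ around $0$ so that $\Theta$ is regular along $Z$ and the $(e_i)_{|Z}$ are regular. By the equation $\nabla e=e\,\Theta$, all the coefficients of the $e_i$ are then regular on $B$. They define formal sections $\hat e_i$ of $\F$ along the whole of $Z^{\an}$.

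Let $a\in B(L)$, with $a\ne0$. On the surface $U_a$, the section $e_i$ is algebraic outside finitely many fibers. It has no pole along the fiber $\lambda=1$. Otherwise, its leading term would be a non-zero section on an irreducible curve, vanishing to infinite order on $Z$. So $\hat e_i$ extends to a section on the whole fiber of $U$ over $a$.

Let $V\subseteq B^{\an}$ be an affinoid domain and let $R>0$. On $V\times\{|w|\le R\}$, the bundle $w_*\F$ is a summand of a free module, and $\hat e_i$ has coordinates in $\O(V)[[w]]$. We have just seen that these series converge for $|w|\le R$ at each of the finitely many Shilov points of $V$. So they converge on $V\times\{|w|\le R\}$. Hence the $e_i$ extend to sections of $\F$ on $U^{\an}$.

Let $U'$ be the open subset where $\Theta$ is regular. The identity $\nabla e=e\,\Theta$ holds on the connected space $U'^{\an}$. It defines a morphism of connections $(\O^r,d+\Theta)\to\F$. This morphism is bijective at one point, hence everywhere. We conclude by Lemma~\ref{lem:open}.
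\end{proof}

\subsection{Controlling graphs and cohomology}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Clearly i) implies ii). If $\theta$ has a matrix with a pole of order $N$, then $\|\theta\|_\rho=O(\rho^{-N})$. So ii) implies iii). Theorem~\ref{th:alg} shows that iii) implies i), and Lemma~\ref{lem:ff} gives the assertion on morphisms.

Near a point at infinity of a test curve, the first radius on the skeleton is $R_1(\rho)$. By (R1), the slope is finite if, and only if, this radius is log-affine near the point. This holds if $\Gamma^{\mathrm{lin}}_{S,1}(\F)$ has finitely many edges. Conversely, if it holds at every point at infinity, the graph has finitely many edges by \cite[Lemma 3.3.2]{PP4}. So iii) and iv) are equivalent.
\end{proof}

\begin{corollary}\label{cor:coh}
Let $U$ be a smooth affine curve, and let $\F$ be a connection on $U^{\an}$ satisfying (DNL) at infinity. Around each point at infinity, choose a small open punctured disk. Assume that $\F$ is free of Liouville numbers at both ends of these punctured disks, in the sense of \cite{PP5}. Then $\F$ is algebraic if, and only if, its de Rham cohomology on each of them is finite dimensional.
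\end{corollary}
\begin{proof}
Under this assumption, Poineau and Pulita prove that the cohomology is finite dimensional exactly when $R_1\cdots R_r$ is log-affine at both ends \cite[Introduction]{PP5}. At the outer end this is automatic. At the puncture it is equivalent to finite slope, by (R1). A meromorphic module has finite slope. Conversely, if the slopes are finite, every point at infinity is standard, and the proof of Proposition~\ref{prop:dim2} applies.
\end{proof}

\end{document}
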